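\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Alt}{{\rm Alt}}
\newcommand{\sub}{{\rm Sub}}
\newcommand{\irs}{{\rm IRS}}
\newcommand{\type}{{\rm type}}
\newcommand{\supp}{{\rm supp}}
\newcommand{\bd}{{\rm bd}}
\newcommand{\set}[1]{\left\lbrace #1\right\rbrace}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}

\begin{document}
\title{\bf Finitely Generated Amenable Groups without Invariant Random Subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct infinite, finitely generated, simple, amenable groups whose only ergodic invariant random subgroups are the Dirac measures at the trivial subgroup and at the whole group. Every non-trivial ergodic measure preserving action of such a group is free, and its space of weak equivalence classes is an interval.

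Our groups satisfy stronger rigidity properties. Their only extreme characters are the trivial one and the regular one. The augmentation ideal is the only non-trivial ideal of their group $C^*$-algebra, and of their group algebra over any field. Every finitely generated, residually finite, amenable group embeds in a group with all of these properties.
\end{abstract}

\section{Introduction}

{\bf (A)} An {\bf invariant random subgroup (IRS)} of a countable group $\Gamma$ is a conjugation invariant probability measure on the compact space $\sub(\Gamma)$ of its subgroups. We write $\irs(\Gamma)$ for the simplex of these measures. They are exactly the distributions of point stabilizers of probability measure preserving actions of $\Gamma$ \cite{AGV14}. The convex combinations of $\delta_{\set{e}}$ and $\delta_\Gamma$ are always present, and we call them {\bf trivial}. A group with only trivial invariant random subgroups is simple in a strong, measure theoretic sense.

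A basic problem of the subject is to decide which groups have many invariant random subgroups and which have few. Kechris and Quorning \cite{KQ19} use co-induction to produce continuum many non-atomic, weakly mixing ones for wreath products and for many HNN-extensions and amalgams. On the other side, the higher rank lattices covered by the Stuck--Zimmer theorem have only atomic ergodic ones \cite{SZ94}, and Thompson's group $V$ has only trivial ones \cite{DM14}. These finitely generated rigid groups are not amenable. There are also amenable groups with only trivial invariant random subgroups, such as ${\rm PSL}_2(\overline{\mathbb F}_p)$ \cite{PT16} and certain limits of alternating groups \cite{TT-D18}, but these are locally finite.

It is much less clear whether an infinite group of this kind can be both finitely generated and amenable. It would have to be simple, and hence not elementary amenable \cite{C80}. The first infinite, finitely generated, simple, amenable groups were found by Juschenko and Monod \cite{JM13} among the topological full groups studied by Matui \cite{M06}, and further families were built by Nekrashevych \cite{N18} and by Kionke and Schesler \cite{KS23}. These constructions rest on actions in which some elements have small support. By amenability, a minimal action on a Cantor set has an invariant measure of full support, so such elements give rise to a non-trivial IRS. We show that this is not forced by amenability.

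\begin{thm}\label{main}
There is an infinite, finitely generated, simple, amenable group $\Gamma$ such that
\[\irs(\Gamma)=\set{t\delta_\Gamma+(1-t)\delta_{\set{e}}\mid 0\leq t\leq 1}.\]
Thus every probability measure preserving action of $\Gamma$ is essentially free on the complement of its set of global fixed points.
\end{thm}

To the best of our knowledge, no infinite, finitely generated, amenable group with this property was known. (A finitely presented, infinite, simple, amenable group was recently announced in \cite{O26}. We make no claim about its invariant random subgroups.)

\medskip
{\bf (B)} Theorem \ref{main} follows from a more precise result. A {\bf character} of $\Gamma$ is a positive definite class function $\phi\colon\Gamma\to\C$ with $\phi(e)=1$. The {\bf augmentation ideal} of a group algebra, or of $C^*(\Gamma)$, is the kernel of the trivial representation.

\begin{thm}\label{full}
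Every finitely generated, residually finite, amenable group embeds in an infinite, finitely generated, simple, amenable group $\Gamma$ with the following properties.

(i) Every character of $\Gamma$ is constant on $\Gamma\setminus\set{e}$. Equivalently, it is a convex combination of the constant function $1$ and the indicator function of $\set{e}$.

(ii) The augmentation ideal is the only non-zero proper closed two-sided ideal of $C^*(\Gamma)$.

(iii) For every field $\Bbbk$, the augmentation ideal is the only non-zero proper two-sided ideal of $\Bbbk[\Gamma]$.

There are continuum many isomorphism classes of such groups $\Gamma$.
\end{thm}

Property (i) is the strongest form of character rigidity, a phenomenon studied in \cite{Be07}, \cite{DM14}, \cite{PT16}. By (ii), every unitary representation of $\Gamma$ on which the group acts non-trivially is weakly equivalent to the regular representation. Also $C^*(\Gamma)$ is just-infinite in the sense of Grigorchuk, Musat and R{\o}rdam \cite{GMR18}. The earlier groups with just-infinite $C^*$-algebra that we know of are locally finite, see \cite{BGS17}. The same goes for the amenable groups with property (iii), see \cite{BHPS76}. The embedding statement strengthens a theorem of Kionke and Schesler \cite{KS23}, who embed every finitely generated, residually finite, amenable group in a finitely generated, simple, amenable group.

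\medskip
{\bf (C)} The group $\Gamma$ is rigid in topological dynamics too. A subgroup is {\bf confined} if $\set{e}$ is not a limit of its conjugates \cite{HZ97}.

\begin{cor}\label{top}
Let $\Gamma$ be as in Theorem \ref{full}. Then no proper subgroup of $\Gamma$ is confined, and every minimal action of $\Gamma$ on a compact Hausdorff space with more than one point is topologically free.
\end{cor}

For amenable groups, invariant random subgroups classify measure preserving actions up to weak equivalence. So we also obtain a finitely generated infinite group whose space of weak equivalence classes is as small as possible.

\begin{cor}\label{weak}
Let $\Gamma$ be as in Theorem \ref{full} and let $(X,\mu)$ be a non-atomic standard probability space. The measure of the set of global fixed points defines a homeomorphism from the space of weak equivalence classes of actions of $\Gamma$ on $(X,\mu)$ onto $[0,1]$. In particular, all ergodic actions of $\Gamma$ on $(X,\mu)$ are weakly equivalent.
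\end{cor}

\medskip
{\bf (D)} We start with a tower of alternating groups $K_0\leq K_1\leq\cdots$ in which each group acts freely on the set permuted by the next one, as in P.~Hall's construction of the universal locally finite group \cite{H59}. The union $L$ of this tower is very rigid. We then adjoin infinite products $s_1s_2s_3\cdots$, with $s_n\in K_{n+1}$, which make the group finitely generated.

Such ``directed'' elements go back to Grigorchuk's groups \cite{G84}. Their use in building simple groups, through commuting conjugates of a perfect group, follows \cite{N18} and the telescopes of \cite{KS23}. The amenability argument is the one of \cite{JM13} and Juschenko, Nekrashevych and de la Salle \cite{JNS16}. The use of commutators to pass from $L$ to $\Gamma$ is in the spirit of \cite{BHPS76} and \cite{Be07}.

The new point is to use two different families of permutation representations. The sets $\Omega_n$, on which the earlier groups of the tower act freely, give rigidity. The sets $Y_n$, which consist of pairs of subsets of $\Omega_n$, give amenability. Each generator moves at most one point of $Y_n$ out of $Y_n$, and this is all that the amenability argument needs. The construction is explicit, and the proof of Theorem \ref{main} uses only textbook facts.

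In Section 2 we relate characters to invariant random subgroups. Sections 3 and 4 contain the construction and the proof of finite generation. Amenability is proved in Section 5, and characters and ideals are determined in Section 6. Section 7 completes the proofs of the results above.

\section{Characters and invariant random subgroups}

This section collects the general facts that turn character rigidity into statements about subgroups.

\begin{prop}\label{chartoirs}
Let $\Gamma$ be a countably infinite simple group, all of whose characters are convex combinations of $1$ and the indicator function of $\set{e}$. Then every IRS of $\Gamma$ is trivial.
\end{prop}

\begin{proof}
Let $\theta\in\irs(\Gamma)$. Consider the representation on $\int^\oplus\ell^2(\Gamma/\Lambda)\,d\theta(\Lambda)$ and the unit vector $\xi=(\delta_\Lambda)_\Lambda$. Its matrix coefficient is $\phi(\gamma)=\theta(\set{\Lambda\mid\gamma\in\Lambda})$, which is a character. So $\phi$ has a constant value $t\in[0,1]$ on $\Gamma\setminus\set{e}$.

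The regular representation has no non-zero invariant vectors, so the projection of $\xi$ to the space of invariant vectors has squared norm $t$. On the other hand, $\ell^2(\Gamma/\Lambda)$ has a non-zero invariant vector only when $\Lambda$ has finite index, that is, when $\Lambda=\Gamma$. Hence $t=\theta(\set{\Gamma})$. It follows that for each $\gamma\neq e$ the proper subgroups containing $\gamma$ form a null set.
\end{proof}

\begin{prop}\label{irstoconf}
Let $\Gamma$ be a finitely generated amenable group with only trivial invariant random subgroups. Then no proper subgroup of $\Gamma$ is confined. Moreover, every minimal action on a compact Hausdorff space with more than one point is topologically free.
\end{prop}

\begin{proof}
As $\Gamma$ is finitely generated, it is an isolated point of $\sub(\Gamma)$. So the closure of the conjugacy class of a proper subgroup does not contain $\Gamma$. By amenability this closure carries an IRS, which can only be $\delta_{\set{e}}$.

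A minimal action as in the statement has no global fixed point, and it has an invariant Radon probability measure of full support. The distribution of the stabilizers must be $\delta_{\set{e}}$. Thus the fixed point set of each $\gamma\neq e$ is null, and so has empty interior.
\end{proof}

We will also use the following standard fact about permutations: {\it a family of $3$-cycles whose supports form a connected hypergraph covering a finite set $\Omega$ generates $\Alt(\Omega)$.}

\section{A tower of alternating groups}

We now set up the finite groups, the finite sets and the homomorphisms out of which $\Gamma$ will be assembled.

\subsection{The groups $K_n$}

Let $J=\set{1,2,3,4,5,6,+,-}$. Put $K_0=\Alt(5)$ and
\[\Omega_{n+1}=K_n\times J,\qquad K_{n+1}=\Alt(\Omega_{n+1}).\]
We refer to $K_n\times\set{j}$ as {\bf sheet $j$} of $\Omega_{n+1}$. The group $K_n$ acts freely on $\Omega_{n+1}$ by $k(z,j)=(kz,j)$. Since $|J|$ is even, these permutations are even, and we use this action to identify $K_n$ with a subgroup of $K_{n+1}$. The union $L=\bigcup_nK_n$ is a simple, locally finite group.

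\begin{lem}\label{hall}
(1) Every isomorphism between finite subgroups of $L$ is given by conjugation by an element of $L$.

(2) Every finite subgroup of $L$ is centralized by arbitrarily large finite elementary abelian $2$-subgroups of $L$.
\end{lem}

\begin{proof}
(1) Let $\alpha\colon Q\to Q'$ be an isomorphism between subgroups of $K_n$. Both act freely on $K_n$, so there is a permutation $\sigma$ of $K_n$ with $\sigma(qz)=\alpha(q)\sigma(z)$ for all $q\in Q$ and $z\in K_n$. The permutation $(z,j)\mapsto(\sigma(z),j)$ is even and conjugates each $q$ to $\alpha(q)$.

(2) The permutations $(z,j)\mapsto(zk^{-1},j)$, for $k\in K_n$, form a copy of $K_n$ in $K_{n+1}$ which centralizes $K_n$. Now take $n$ large.
\end{proof}

\subsection{The sets $Y_n$}

We define by induction transitive $K_n$-sets $Y_n$, with $Y_0\subseteq Y_1\subseteq\cdots$, and a common base point $o$. Let $Y_0=K_0$, with the action by left translation, and let $o$ be its identity element. Given $Y_n$, let $P_n$ be the stabilizer of $o$ in $K_n$. For $y\in Y_n$ put
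\[C_n(y)=\set{z\in K_n\mid z\cdot o=y}.\]
These sets are the left cosets of $P_n$. Let $Y_{n+1}$ be the set of ordered pairs $(D_+,D_-)$ of disjoint subsets of $\Omega_{n+1}$ with $|D_+|=|D_-|=|P_n|$. The group $K_{n+1}$ acts transitively on $Y_{n+1}$. We identify $Y_n$ with a proper subset of $Y_{n+1}$ through the $K_n$-equivariant injection
\[y\mapsto\big(C_n(y)\times\set{+},\ C_n(y)\times\set{-}\big).\]
Then $L$ acts transitively on $Y=\bigcup_nY_n$. Each $P_n$ is a proper subgroup of the simple group $K_n$, so its conjugates have trivial intersection.

For $n\geq1$ and $y=(D_+,D_-)\in Y_n$, define the {\bf body} and the {\bf flip} of $y$ at level $n$ by
\[\bd_n(y)=D_+\cup D_-\subseteq\Omega_n,\qquad\iota_n(y)=(D_-,D_+)\in Y_n.\]
Both maps are $K_n$-equivariant, and the following two facts are immediate.

\begin{itemize}
\item[(Y1)] The map $\iota_n$ has no fixed points, and $\iota_n(Y_{n-1})\cap Y_{n-1}=\emptyset$.
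\item[(Y2)] Distinct points of $Y_{n-1}$ have disjoint bodies at level $n$.
\end{itemize}

\subsection{The homomorphisms $s_n$}

For the rest of the construction, fix a finitely generated, perfect, residually finite, amenable group $H$, and put
\[B=\Alt(10)\times H.\]
The group $B$ is finitely generated, perfect and amenable. For Theorem \ref{main} it is enough to take $H$ trivial. Choose finite index normal subgroups $H_1\geq H_2\geq\cdots$ of $H$ with trivial intersection and $[H:H_n]\leq|K_{n-1}|$. This is possible since we allow repetitions.

Fix $n\geq1$ and write $o=(D_+,D_-)\in Y_n$. The number $N=|\Omega_n|$ is even. Label the points of $\Omega_n$ by $1,\ldots,N$ so that $2\in D_+$ and $3\in D_-$. We choose the following elements of $K_n$, suppressing $n$ from the notation.

\begin{itemize}
\item Let $h_1=(1\ 2\ 3)$ and $h_2=(2\ 3\ \cdots\ N)$. These generate $K_n$, and both send $2$ to $3$.
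\item Let $u$ be such that $u\cdot o=\iota_n(o)$.
\item For $\alpha\in H/H_n$, let $k_\alpha$ be an element fixing the point $2$, chosen so that the points $k_\alpha^{-1}\cdot o$ are distinct from each other and from $o$.
\end{itemize}
The last choice is possible. Indeed, the orbit of $o$ under the stabilizer of $2$ contains every point of $Y_n$ with first coordinate $D_+$, and there are more than $|K_{n-1}|$ of these.

Let $\Sigma_n\subseteq\Omega_{n+1}$ consist of the following points, which we call {\bf slots}:
\[e_j=(e,j)\ \ (1\leq j\leq6),\qquad v_i=(h_i,i)\ \ (i=1,2),\]
\[w_\pm=(u,\pm),\qquad d_\alpha=(k_\alpha,3)\ \ (\alpha\in H/H_n).\]
By the choices above, any two distinct slots $(k,j)$ and $(k',j)$ in the same sheet satisfy
\begin{equation}\label{slots}
kk'^{-1}\notin P_n\qquad\text{and}\qquad kk'^{-1}\,\bd_n(o)\cap\bd_n(o)\neq\emptyset.
\end{equation}

Define $\rho_n\colon B\to\Alt(\Sigma_n)$ as follows. The group $\Alt(10)$ acts in the natural way on the ten slots $e_1,\ldots,e_6,v_1,v_2,w_+,w_-$, and $H$ acts on the slots $d_\alpha$ by left translation of $\alpha$. The latter permutations are even because $H$ is perfect. For each $b\neq e$ we have $\rho_n(b)\neq e$ for all large $n$.

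By (\ref{slots}), distinct slots lie in distinct $P_n$-orbits. So for each $y\in Y_n$ the map $(z,\omega)\mapsto z\omega$ is injective on $C_n(y)\times\Sigma_n$. Denote its image by $R_n(y)\subseteq\Omega_{n+1}$. For $b\in B$, define $s_n(y,b)\in K_{n+1}$ to be the identity outside $R_n(y)$ and
\[s_n(y,b)(z\omega)=z\,\rho_n(b)(\omega)\qquad(z\in C_n(y),\ \omega\in\Sigma_n).\]
Then $b\mapsto s_n(y,b)$ is a homomorphism with the same kernel as $\rho_n$.

\begin{lem}\label{sn}
Let $n\geq1$, $y\in Y_n$ and $b\in B$.

(1) For $k\in K_n$ we have $k\,s_n(y,b)\,k^{-1}=s_n(k\cdot y,b)$.

(2) The element $s_n(y,b)$ fixes every point of $Y_n\setminus\set{\iota_n(y)}$. In particular it fixes $y$, and if $y\in Y_{n-1}$, it fixes every point of $Y_{n-1}$.

(3) If $y,y'\in Y_{n-1}$ are distinct, then $R_n(y)\cap R_n(y')=\emptyset$.
\end{lem}

\begin{proof}
Statement (1) holds because $kC_n(y)=C_n(k\cdot y)$.

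For (2), note that $C_n(y)u=C_n(\iota_n(y))$. So $R_n(y)$ meets the sheets $\pm$ exactly in $C_n(\iota_n(y))\times\set{\pm}$. If $y'\in Y_n$ and $y'\neq\iota_n(y)$, then $s_n(y,b)$ fixes the sets $C_n(y')\times\set{\pm}$ pointwise, and hence it fixes $y'$. The last sentence of (2) follows from (Y1).

For (3), suppose that $z(k,j)=z'(k',j)$, where $z\in C_n(y)$, $z'\in C_n(y')$ and $(k,j),(k',j)$ are slots. Then $z'=zkk'^{-1}$, and $k\neq k'$ since $y\neq y'$. By (\ref{slots}), the set $\bd_n(y')=zkk'^{-1}\bd_n(o)$ meets $z\,\bd_n(o)=\bd_n(y)$. This contradicts (Y2).
\end{proof}

Lemma \ref{sn}(3) says that the copies of $B$ attached to the points of $Y_{n-1}$ commute. We next show that the copies attached to all the points of $Y_n$ are very far from commuting. Let $B_0=\Alt(8)\leq\Alt(10)$ be the subgroup fixing $w_+$ and $w_-$, and let
\[\Omega^0_{n+1}=K_n\times\set{1,\ldots,6}.\]

\begin{lem}\label{engine}
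For every $n\geq1$, the groups $s_n(y,B_0)$, for $y\in Y_n$, generate $\Alt(\Omega^0_{n+1})$.
\end{lem}

\begin{proof}
Let $E\leq\Alt(\Omega^0_{n+1})$ be the group they generate. For $\sigma\in\Alt(6)$ and $Z\subseteq K_n$, let $\sigma[Z]$ be the permutation which sends $(z,j)$ to $(z,\sigma(j))$ for $z\in Z$, $1\leq j\leq 6$, and fixes all other points. Put
\[\mathcal A=\set{Z\subseteq K_n\mid\sigma[Z]\in E\text{ for all }\sigma\in\Alt(6)}.\]
By permuting only the slots $e_j$, we see that $\mathcal A$ contains each $C_n(y)$. It is closed under disjoint unions, so it contains $K_n$, and therefore it is closed under complements. The commutator of $\sigma[Z]$ and $\sigma'[Z']$ is $[\sigma,\sigma'][Z\cap Z']$ and $\Alt(6)$ is perfect, so $\mathcal A$ is closed under intersections. Thus $\mathcal A$ is a Boolean algebra.

\medskip
\textbf{Claim:} {\it Let $Z\in\mathcal A$ and $i\in\set{1,2}$. Then $Zh_i\in\mathcal A$, and $E$ contains the product of the disjoint $3$-cycles $\big((zh_i,i)\ (z,3)\ (z,4)\big)$ for $z\in Z$.}

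\medskip
{\it Proof of Claim.} We may assume that $\emptyset\neq Z\subseteq C_n(y)$ for some $y$. For $j\in\set{1,2,5,6}$ put
\[g_j=\prod_{z\in Z}\big((zh_i,j)\ (z,3)\ (z,4)\big).\]
Choose $b\in B_0$ which sends $e_5$ to $v_i$ and fixes $e_3$ and $e_4$. Conjugating $(5\ 3\ 4)[Z]$ by $s_n(y,b)$ gives $g_i$, so $g_i\in E$. Conjugating further by $\sigma[K_n]$, where $\sigma$ fixes $3$ and $4$, shows that all four elements $g_j$ are in $E$.

The six-point sets $\big(\set{zh_i}\times\set{1,2,5,6}\big)\cup\big(\set{z}\times\set{3,4}\big)$, for $z\in Z$, are pairwise disjoint. The $g_j$ generate an alternating group of degree six acting diagonally on them. In particular $(1\ 2\ 5)[Zh_i]\in E$. Conjugating this element by the $\sigma[K_n]$, for $\sigma\in\Alt(6)$, gives $Zh_i\in\mathcal A$. \hfill$\diamond$

\medskip
As $h_1$ and $h_2$ generate the finite group $K_n$, the algebra $\mathcal A$ is invariant under all right translations. It contains the left cosets of $P_n$, so it contains the conjugates of $P_n$ and their intersection $\set{e}$. Hence it contains all singletons. So for every $z\in K_n$, the group $E$ contains $\Alt(\set{z}\times\set{1,\ldots,6})$ and, by the Claim, the $3$-cycles $\big((zh_i,i)\ (z,3)\ (z,4)\big)$ for $i=1,2$. The supports of the $3$-cycles thus obtained form a connected hypergraph on $\Omega^0_{n+1}$, again because $h_1$ and $h_2$ generate $K_n$.
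\end{proof}

\section{The group $\Gamma$}

In this section we define $\Gamma$ and prove that it contains the whole tower.

Let $\mathcal K=\prod_NK_N\big/\bigoplus_NK_N$ be the group of sequences modulo eventual equality. We view $L$ as the subgroup of eventually constant sequences. For $\gamma\in\mathcal K$, we write $\gamma_N\in K_N$ for the $N$-th term of a representative. Statements about $\gamma_N$ for all large $N$ do not depend on the representative.

For $n\geq1$, $y\in Y_n$ and $b\in B$, define the {\bf tail} $t_n(y,b)\in\mathcal K$ by
\[t_n(y,b)_N=s_n(y,b)\,s_{n+1}(y,b)\cdots s_{N-1}(y,b)\qquad(N>n).\]

\begin{lem}\label{tails}
Let $n\geq1$ and $y\in Y_n$.

(1) For $k\in K_n$ we have $k\,t_n(y,b)\,k^{-1}=t_n(k\cdot y,b)$. In particular, $t_n(y,B)$ commutes with the stabilizer of $y$ in $K_n$.

(2) The map $b\mapsto t_n(y,b)$ is an injective homomorphism. We have $t_n(y,b)=s_n(y,b)\,t_{n+1}(y,b)$, and $s_n(y,B)$ commutes with $t_{n+1}(y,B)$.

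(3) If $y,y'\in Y_{n-1}$ are distinct, then $t_n(y,B)$ and $t_n(y',B)$ commute.
\end{lem}

\begin{proof}
Statement (1) follows from Lemma \ref{sn}(1), applied at each level $j\geq n$.

Let $n\leq i<j$. The group $s_i(y,B)\leq K_j$ fixes $y$ by Lemma \ref{sn}(2), so it commutes with $s_j(y,B)$ by Lemma \ref{sn}(1). This gives (2), except for injectivity. If $t_n(y,b)=e$, then $s_N(y,b)=e$ for all large $N$, and so $b=e$.

In (3), for $n\leq i<j$ the group $s_i(y,B)$ fixes $y'$, so it commutes with $s_j(y',B)$, and the same holds with $y$ and $y'$ exchanged. The groups $s_i(y,B)$ and $s_i(y',B)$ commute by Lemma \ref{sn}(3).
\end{proof}

Now define
\[\Gamma=\langle K_1,\ t_1(o,B)\rangle\leq\mathcal K.\]
This group is finitely generated and contains a copy of $H$.

\begin{prop}\label{generation}
For every $n\geq1$, the group $\Gamma$ contains $K_n$ and all the tails $t_n(y,b)$ with $y\in Y_n$ and $b\in B$. In particular, $L\leq\Gamma$.
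\end{prop}

\begin{proof}
The case $n=1$ follows from Lemma \ref{tails}(1). Assume the statement for $n$.

The group $E=\Alt(\Omega^0_{n+1})$ fixes $Y_n$ pointwise, so it commutes with $t_{n+1}(y,B)$ for every $y\in Y_n$. For $b\in B_0$, conjugation by $t_n(y,b)\in\Gamma$ therefore agrees on $E$ with conjugation by $s_n(y,b)$. By Lemma \ref{engine}, $\Gamma\cap E$ is a normal subgroup of $E$.

If $y,y'\in Y_n$ are distinct, then $t_{n+1}(y,B)$ and $t_{n+1}(y',B)$ commute with each other and with $E$. So for $b,b'\in B_0$,
\[[s_n(y,b),s_n(y',b')]=[t_n(y,b),t_n(y',b')]\in\Gamma\cap E.\]
These commutators cannot all be trivial, since otherwise $s_n(o,B_0)$ would be a non-trivial proper normal subgroup of the simple group $E$. Hence $E\leq\Gamma$.

It follows that $t_{n+1}(y,b)=s_n(y,b)^{-1}t_n(y,b)\in\Gamma$ for $y\in Y_n$ and $b\in B_0$. By Lemma \ref{tails}(2),
\[t_n(y,c)\,t_{n+1}(y,b)\,t_n(y,c)^{-1}=t_{n+1}(y,cbc^{-1}).\]
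As $\Alt(10)$ is simple, we get $t_{n+1}(y,\Alt(10))\leq\Gamma$, and so $s_n(y,\Alt(10))\leq\Gamma$.

Let $z\in K_n$, and choose $c\in\Alt(10)$ which sends $e_1$ to $w_+$ and fixes $e_3$ and $e_4$. Conjugating $\big((z,1)\ (z,3)\ (z,4)\big)\in E$ by $s_n(z\cdot o,c)$ shows that $\big((zu,+)\ (z,3)\ (z,4)\big)\in\Gamma$. The same argument works for sheet $-$. Together with $E$, these $3$-cycles generate $K_{n+1}$. So $K_{n+1}\leq\Gamma$.

Finally, $t_{n+1}(o,b)=s_n(o,b)^{-1}t_n(o,b)\in\Gamma$ for all $b\in B$. Conjugating by $K_{n+1}$ gives the remaining tails at level $n+1$.
\end{proof}

\section{Amenability}

We will show that $L$ is co-amenable in $\Gamma$, by identifying $\Gamma/L$ with a space of finitely supported configurations on $Y$.

\begin{lem}\label{action}
For $\gamma\in\Gamma$ and $y\in Y$, the sequence $\gamma_N\cdot y$ is eventually constant. Its eventual value $\gamma\cdot y$ defines an action of $\Gamma$ on $Y$ extending that of $L$. For $\gamma=t_1(o,b)$ and all $n\geq1$ we have
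\[\gamma\cdot o=o,\qquad\gamma\cdot Y_n\subseteq Y_{n+1},\qquad|\gamma\cdot Y_n\setminus Y_n|\leq1.\]
\end{lem}

\begin{proof}
Let $\gamma=t_1(o,b)$ and $y\in Y_n$. For $j>n$, the element $s_j(o,b)$ fixes $y$ by Lemma \ref{sn}(2). So for $N>n$,
\[\gamma_N\cdot y=\big(s_1(o,b)\cdots s_{n-1}(o,b)\big)\,s_n(o,b)\cdot y.\]
The product in parentheses lies in $K_n$, so it preserves $Y_n$ and $Y_{n+1}$. The element $s_n(o,b)\in K_{n+1}$ moves at most one point of $Y_n$. All the factors fix $o$. This proves the assertions about $t_1(o,b)$.

Eventual constancy is clear for elements of $K_1$, and it passes to products. Since $K_1\cup t_1(o,B)$ is a symmetric generating set, the lemma follows.
\end{proof}

Let $B^{(Y)}$ be the group of finitely supported functions $f\colon Y\to B$. The group $\Gamma$ acts on it by $(\gamma\cdot f)(y)=f(\gamma^{-1}\cdot y)$. When $\supp f\subseteq Y_{n-1}$, put
\[s_n(f)=\prod_{y\in Y_{n-1}}s_n(y,f(y)),\qquad t_n(f)=\prod_{y\in Y_{n-1}}t_n(y,f(y)).\]
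The factors in each product commute, so $s_n$ and $t_n$ are homomorphisms on $B^{Y_{n-1}}$. The factors of $s_n(f)$ fix $Y_{n-1}$ pointwise, so they commute with the factors of $t_{n+1}(f)$. Hence
\begin{equation}\label{step}
t_n(f)=t_{n+1}(f)\,s_n(f).
\end{equation}
Likewise $t_n(f)_N=s_{N-1}(f)\cdots s_n(f)$ for all large $N$. If $f$ is non-trivial, then $s_N(f)\neq e$ for all large $N$, by Lemma \ref{sn}(3) and the choice of $\rho_N$. So $t_n$ is injective.

\begin{prop}\label{normalform}
For every $\gamma\in\Gamma$ there is a unique $c(\gamma)\in B^{(Y)}$ such that
\[\gamma=t_n(c(\gamma))\,\gamma_n\qquad\text{for all large }n.\]
The map $c$ is onto and satisfies $c(\gamma\gamma')=c(\gamma)\,(\gamma\cdot c(\gamma'))$. Moreover, $c(\gamma)$ is trivial if and only if $\gamma\in L$.
\end{prop}

\begin{proof}
Uniqueness follows from the injectivity of $t_n$. For $\gamma\in L$ the formula holds with $c(\gamma)$ trivial, and conversely it shows that $\gamma\in L$ when $c(\gamma)$ is trivial. For $\gamma=t_m(f)$, iterating (\ref{step}) shows that it holds with $c(\gamma)=f$. This covers the generators $t_1(o,b)$, and it shows that $c$ is onto, since $t_m(f)\in\Gamma$ by Proposition \ref{generation}.

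Suppose that the formula holds for $\gamma$ and $\gamma'$, with $f=c(\gamma)$ and $f'=c(\gamma')$. For large $n$, the element $\gamma_n$ agrees with $\gamma$ on $\supp f'$, and the supports of $f$, $f'$ and $\gamma\cdot f'$ lie in $Y_{n-1}$. By Lemma \ref{tails}(1),
\[\gamma\gamma'=t_n(f)\,\gamma_n\,t_n(f')\,\gamma'_n=t_n(f)\,t_n(\gamma\cdot f')\,\gamma_n\gamma'_n=t_n\big(f\,(\gamma\cdot f')\big)\,(\gamma\gamma')_n.\]
This proves the cocycle identity and, by induction on word length, the existence of $c(\gamma)$ for every $\gamma$.
\end{proof}

\begin{thm}\label{amenable}
The group $\Gamma$ is amenable.
\end{thm}

\begin{proof}
By Proposition \ref{normalform}, the formula $\gamma\star f=c(\gamma)\,(\gamma\cdot f)$ defines a transitive action of $\Gamma$ on $B^{(Y)}$ in which the trivial function has stabilizer $L$. Let $\kappa$ be the associated representation on $\ell^2(B^{(Y)})\cong\ell^2(\Gamma/L)$. As $L$ is locally finite, $\kappa$ is weakly contained in the regular representation. So it suffices to find almost invariant vectors for $\kappa$.

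Fix a finite generating set $S$ of $B$, a number $\epsilon>0$ and an integer $m\geq1$. Let $\lambda_B$ be the left regular representation of $B$. Since $B$ is amenable, there is a non-negative unit vector $\eta\in\ell^2(B)$ with $\langle\lambda_B(b)\eta,\eta\rangle\geq1-\epsilon$ for all $b\in S$. Write $\eta=\cos(\beta)\delta_e+\sin(\beta)\eta'$, where $0\leq\beta\leq\pi/2$ and $\eta'$ is a unit vector orthogonal to $\delta_e$. Define
\[\psi=\frac1m\sum_{n=1}^m1_{Y_n},\qquad\xi_y=\cos(\beta\psi(y))\,\delta_e+\sin(\beta\psi(y))\,\eta'\quad(y\in Y).\]
Then $\xi_o=\eta$, and $\xi_y=\delta_e$ for $y\notin Y_m$. So $\xi(f)=\prod_{y\in Y}\xi_y(f(y))$ defines a unit vector in $\ell^2(B^{(Y)})$. It is fixed by $K_1$, because $\psi$ is $K_1$-invariant and $c$ is trivial on $K_1$.

Let $\gamma=t_1(o,b)$ with $b\in S$, and put $\Delta(y)=\psi(\gamma^{-1}\cdot y)-\psi(y)$. Apply Lemma \ref{action} to $\gamma$ and $\gamma^{-1}$. These elements change the least $n\geq1$ with $y\in Y_n$ by at most one, so $|\Delta(y)|\leq1/m$. Also $|\gamma\cdot Y_n\,\triangle\,Y_n|\leq2$ for each $n$, so $\sum_y|\Delta(y)|\leq2$. Hence $\sum_y\Delta(y)^2\leq2/m$. The element $\gamma$ fixes $o$, and $c(\gamma)$ is equal to $b$ at $o$ and trivial elsewhere. Therefore
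\[\langle\kappa(\gamma)\xi,\xi\rangle=\langle\lambda_B(b)\eta,\eta\rangle\prod_{y\neq o}\cos(\beta\Delta(y))\geq1-\epsilon-\frac{\pi^2}{8}\cdot\frac2m.\]
As $\epsilon$ and $m$ are arbitrary, the proof is complete.
\end{proof}

\section{Characters and ideals}

Here we use the freeness of the action of $K_n$ on $\Omega_{n+1}$. All the rigidity properties of $\Gamma$ come from the next lemma, together with Lemma \ref{hall}.

\begin{lem}\label{displace}
Let $p$ be a prime, $F\subseteq\Gamma\setminus\set{e}$ a finite set and $m\geq1$. There are elements $a_{\gamma,i}$, for $\gamma\in F$ and $1\leq i\leq m$, such that the $2m|F|$ elements
\[a_{\gamma,i},\qquad\gamma a_{\gamma,i}\gamma^{-1}\]
form a basis of an elementary abelian $p$-subgroup of $L$.
\end{lem}

\begin{proof}
Let $\gamma\in F$ and $f=c(\gamma)$. By Proposition \ref{normalform} and (\ref{step}), for all large $n$ we have
\begin{equation}\label{decomp}
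\gamma=t_{n+1}(f)\,s_n(f)\,\gamma_n,\qquad\gamma_{n+1}=s_n(f)\,\gamma_n.
\end{equation}
The only slot in sheet $6$ is $e_6$. So within sheet $6$, the permutation $s_n(f)$ can move only points of $W_\gamma\times\set{6}$, where
\[W_\gamma=\bigcup_{y\in\supp f}C_n(y),\qquad\frac{|W_\gamma|}{|K_n|}=\frac{|\supp f|}{|Y_n|}\to0\quad\text{as }n\to\infty.\]

We claim that $\gamma_n\neq e$ for all large $n$. This is clear if $f$ is trivial. Otherwise, for large $n$, the permutation $s_n(f)$ is non-trivial and has a fixed point in $\Omega_{n+1}$. So it is not in $K_n$, and $\gamma_{n+1}\neq e$ by (\ref{decomp}).

Fix a large $n$ which works for all $\gamma\in F$. We choose sets $Z_{\gamma,i}\subseteq K_n$ of size $2p$ so that $\gamma_nZ_{\gamma,i}\cap W_\gamma=\emptyset$ and the $2m|F|$ sets $Z_{\gamma,i}$, $\gamma_nZ_{\gamma,i}$ are pairwise disjoint. The points can be chosen one at a time, because left translation by $\gamma_n$ has no fixed points, $|W_\gamma|\leq|K_n|/2$, and the number of points needed does not depend on $n$.

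Let $a_{\gamma,i}\in K_{n+1}$ be a product of two disjoint $p$-cycles with support $Z_{\gamma,i}\times\set{6}$. Then $\gamma_na_{\gamma,i}\gamma_n^{-1}$ has support $\gamma_nZ_{\gamma,i}\times\set{6}$. It commutes with $s_n(f)$, since their supports are disjoint. It fixes $Y_n$ pointwise, so it also commutes with $t_{n+1}(f)$. By (\ref{decomp}),
\[\gamma a_{\gamma,i}\gamma^{-1}=\gamma_na_{\gamma,i}\gamma_n^{-1}.\]
So the elements in the statement are permutations of order $p$ with pairwise disjoint supports.
\end{proof}

\begin{prop}\label{simple}
The group $\Gamma$ is simple.
\end{prop}

\begin{proof}
Let $\Lambda$ be a normal subgroup containing some $\gamma\neq e$. By Lemma \ref{displace} there is $a\in L$ such that $\gamma a\gamma^{-1}a^{-1}$ is a non-trivial element of $\Lambda\cap L$. Since $L$ is simple, $L\leq\Lambda$.

In $\Gamma/\Lambda$, the element $t_1(o,b)$ has the same image as $t_2(o,b)$, and hence as $t_2(y,b)$ for every $y\in Y_1$. Taking $y\neq o$ and using Lemma \ref{tails}(3), we see that the image of $t_1(o,B)$ is abelian. As $B$ is perfect, this image is trivial. Thus $\Lambda=\Gamma$.
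\end{proof}

Let $Q\leq L$ be a finite elementary abelian $p$-group, and let $\Bbbk$ be a field containing a primitive $p$-th root of unity. For a homomorphism $\chi\colon Q\to\Bbbk^\times$, put
\[q_\chi=\frac1{|Q|}\sum_{a\in Q}\chi(a)^{-1}a\in\Bbbk[Q].\]
These are orthogonal idempotents with sum $e$, and $aq_\chi=q_\chi a=\chi(a)q_\chi$ for $a\in Q$. If $\gamma\in\Gamma$ and both $a$ and $\gamma a\gamma^{-1}$ lie in $Q$, then computing $q_\chi\gamma aq_\chi$ in two ways gives
\begin{equation}\label{vanish}
\chi(a)\neq\chi(\gamma a\gamma^{-1})\ \Longrightarrow\ q_\chi\gamma q_\chi=0.
\end{equation}

\begin{thm}\label{characters}
Every character of $\Gamma$ has a constant value $t\in[0,1]$ on $\Gamma\setminus\set{e}$.
\end{thm}

\begin{proof}
Write the character as $\phi=\tau\circ\pi$, where $\pi$ is a homomorphism into the unitary group of a von Neumann algebra with a faithful normal tracial state $\tau$. By Lemma \ref{hall}(1), the involutions of $L$ are all conjugate. Let $t\in[-1,1]$ be the value of $\phi$ on them.

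In this proof, $Q$ ranges over the finite elementary abelian $2$-subgroups of $L$. Let $p_Q=|Q|^{-1}\sum_{a\in Q}\pi(a)$. Then
\begin{equation}\label{traces}
\tau(p_Q)=t+\frac{1-t}{|Q|},\qquad\tau(\pi(q_\chi))=\frac{1-t}{|Q|}\quad\text{for }\chi\neq1.
\end{equation}
If $Q\leq Q'$, then $p_{Q'}\leq p_Q$, and so $\|p_Q-p_{Q'}\|_2^2\leq2/|Q|$. Given $Q_1$ and $Q_2$, Lemma \ref{hall}(2) provides $Q_3$ which is larger than both and centralizes both. Comparing consecutive terms in the sequence $Q_1$, $Q_1Q_3$, $Q_3$, $Q_2Q_3$, $Q_2$, we get
\[\|p_{Q_1}-p_{Q_2}\|_2\leq4\sqrt{2/\min\set{|Q_1|,|Q_2|}}.\]
Hence there is a projection $p_\infty$ such that $\|p_Q-p_\infty\|_2\to0$ as $|Q|\to\infty$. We have $\tau(p_\infty)=t$, and in particular $t\geq0$.

By Lemma \ref{displace}, for each $\gamma\in\Gamma$ there are arbitrarily large $Q$ with $\gamma Q\gamma^{-1}\leq L$. Since $\pi(\gamma)p_Q\pi(\gamma)^{-1}=p_{\gamma Q\gamma^{-1}}$, the projection $p_\infty$ commutes with $\pi(\Gamma)$. Each involution $a\in L$ lies in arbitrarily large $Q$, by Lemma \ref{hall}(2), so $\pi(a)p_\infty=p_\infty$. Thus $\set{\gamma\mid\pi(\gamma)p_\infty=p_\infty}$ is a non-trivial normal subgroup. By Proposition \ref{simple}, it is all of $\Gamma$.

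Finally, fix $\gamma\neq e$ and $m\geq1$. Let $Q$ be the group of order $4^m$ given by Lemma \ref{displace} for $p=2$ and $F=\set{\gamma}$. As $\tau$ is a trace,
\[\phi(\gamma)=\sum_\chi\tau\big(\pi(q_\chi\gamma q_\chi)\big).\]
By (\ref{vanish}), the term indexed by $\chi$ vanishes unless $\chi(a_{\gamma,i})=\chi(\gamma a_{\gamma,i}\gamma^{-1})$ for all $i\leq m$. Exactly $2^m$ of the $\chi$ satisfy these equations. By (\ref{traces}), each non-trivial one contributes at most $4^{-m}$ in absolute value. Therefore
\[|\phi(\gamma)-\tau(\pi(\gamma)p_Q)|\leq2^{-m}.\]
Letting $m\to\infty$ gives $\phi(\gamma)=\tau(\pi(\gamma)p_\infty)=\tau(p_\infty)=t$.
\end{proof}

\begin{thm}\label{ideals}
Every non-zero two-sided ideal of $\Bbbk[\Gamma]$, for any field $\Bbbk$, and every non-zero closed two-sided ideal of $C^*(\Gamma)$ contains the augmentation ideal.
\end{thm}

\begin{proof}
First assume that $\Bbbk$ contains a primitive $p$-th root of unity $\zeta$, for some prime $p$.

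\medskip
\textbf{Claim:} {\it Let $x\in\Bbbk[\Gamma]$ have coefficient $1$ at $e$. There are $Q$ and $\chi$ as above such that $q_\chi xq_\chi=q_\chi$, and such that every two-sided ideal of $\Bbbk[\Gamma]$ containing $q_\chi$ contains $\gamma-e$ for all $\gamma\in\Gamma$.}

\medskip
{\it Proof of Claim.} Let $F\subseteq\Gamma\setminus\set{e}$ be a non-empty finite set containing $\supp(x)\setminus\set{e}$. Apply Lemma \ref{displace} with $m=1$, and let $Q$ be the resulting group. Define $\chi$ on the basis of $Q$ by $\chi(a_{\gamma,1})=1$ and $\chi(\gamma a_{\gamma,1}\gamma^{-1})=\zeta$. Then $q_\chi xq_\chi=q_\chi$ by (\ref{vanish}).

Let $I$ be an ideal containing $q_\chi$. The automorphisms of $Q$ act transitively on the non-trivial homomorphisms $Q\to\Bbbk^\times$, and they are induced by conjugation in $L$, by Lemma \ref{hall}(1). So $I$ contains $q_{\chi'}$ for every $\chi'\neq1$, and hence it contains $e-q_1$. Therefore $a-e=(a-e)(e-q_1)\in I$ for all $a\in Q$. The normal subgroup $\set{\gamma\mid\gamma-e\in I}$ is thus non-trivial, and so it is all of $\Gamma$. \hfill$\diamond$

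\medskip
A non-zero ideal of $\Bbbk[\Gamma]$ contains an element with coefficient $1$ at $e$, so the Claim proves the theorem for such $\Bbbk$. For a general field, choose a prime $p$ different from the characteristic and put $\Bbbk'=\Bbbk(\zeta)$. If $I$ is a non-zero ideal of $\Bbbk[\Gamma]$, then the ideal $\Bbbk'\otimes_\Bbbk I$ contains every $\gamma-e$, and its intersection with $\Bbbk[\Gamma]$ is $I$.

Now let $I$ be a non-zero closed ideal of $C^*(\Gamma)$. By Theorem \ref{amenable}, the canonical trace $\tau_0$ is faithful on $C^*(\Gamma)$. So there is $x'\in I$ with $\tau_0(x')=1$. Choose $x\in\C[\Gamma]$ with $\tau_0(x)=1$ and $\|x-x'\|<1$. Let $q=q_\chi$ be the projection given by the Claim for $x$. Then $\|qx'q-q\|<1$, so $qx'q$ is invertible in $qC^*(\Gamma)q$, and hence $q\in I$. Applying the Claim to $I\cap\C[\Gamma]$, we see that $I$ contains every $\gamma-e$. These elements span a dense subspace of the augmentation ideal.
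\end{proof}

\section{Invariant random subgroups and weak equivalence}

It remains to put the pieces together.

\begin{proof}[Proof of Theorem \ref{main}]
Take $H$ trivial. The group $\Gamma$ is generated by two finite subgroups, isomorphic to $\Alt(480)$ and $\Alt(10)$. It is infinite by Proposition \ref{generation}, amenable by Theorem \ref{amenable} and simple by Proposition \ref{simple}. By Theorem \ref{characters} and Proposition \ref{chartoirs}, all its invariant random subgroups are trivial. So in any probability measure preserving action, almost every stabilizer is $\set{e}$ or $\Gamma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{full}]
Kionke and Schesler \cite{KS24} proved that every finitely generated, residually finite, amenable group embeds in a finitely generated, perfect, amenable branch group $H$. Branch groups are residually finite, so we can run the construction with this $H$. The resulting group $\Gamma$ contains $H$ by Lemma \ref{tails}(2). It is infinite, finitely generated, simple and amenable, as before. Property (i) is Theorem \ref{characters}. Properties (ii) and (iii) follow from Theorem \ref{ideals}, since the augmentation ideal has codimension one.

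There are continuum many isomorphism classes of finitely generated, residually finite, amenable groups \cite{G84}, while a countable group has only countably many finitely generated subgroups. So continuum many isomorphism classes of groups $\Gamma$ occur.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{top} and \ref{weak}]
By Proposition \ref{chartoirs}, $\Gamma$ has only trivial invariant random subgroups. Corollary \ref{top} then follows from Proposition \ref{irstoconf}.

For an action $a$ on $(X,\mu)$, let $\type(a)$ be the distribution of its stabilizers. For every countable amenable group, $\type$ induces a homeomorphism from the space of weak equivalence classes, with the Ab\'ert--Elek topology, onto the space of invariant random subgroups; see \cite{T-D15}, \cite{B18} and the account in \cite[Section 4]{KQ19}. In our case $\type(a)=t\delta_\Gamma+(1-t)\delta_{\set{e}}$, where $t$ is the measure of the set of global fixed points of $a$. An ergodic action on a non-atomic space has $t=0$.
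\end{proof}

\begin{remark}
By Theorem \ref{full}, we can arrange that $\Gamma$ contains the lamplighter group $(\Z/2\Z)\wr\Z$, which has continuum many non-atomic, weakly mixing invariant random subgroups \cite[Section 8]{KQ19}. So having many invariant random subgroups does not pass to overgroups, even within the class of finitely generated amenable groups.
\end{remark}

\begin{remark}
We saw in the proof of Lemma \ref{displace} that every $\gamma\neq e$ has $\gamma_n\neq e$ for all large $n$. Thus $\Gamma$ is locally embeddable into finite groups. Being infinite and simple, it is therefore not finitely presented.
\end{remark}

We do not know whether a group as in Theorem \ref{main} can be finitely presented or have subexponential growth, nor whether Theorem \ref{full} holds without the assumption of residual finiteness.

\end{document}
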